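# Endoscopic transfer and the fundamental lemma for covering groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct endoscopic spaces and canonical transfer factors for every étale metaplectic cover of a reductive $p$-adic group, in particular for every Brylinski–Deligne cover. We prove the transfer of orbital integrals with no restriction on the group, the degree or $p$, and the fundamental lemma for the unit when $p$ is large. We also show that Weissman's obstruction is the only obstruction to a nonzero lift of an elliptic stable character.

## 1. Introduction

Let $F$ be a finite extension of $\mathbb Q_p$ with integers $\mathcal O$, and let $G$ be a connected reductive $F$-group. Let $\widetilde G$ be the cover of $G(F)$ defined by an étale metaplectic cover $\mu$ [De, Zh]. This class contains the Brylinski–Deligne covers [BD] and their extended pure inner forms $\widetilde G_\beta$ [SZ].

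The Langlands program for covers [We, SZ] attaches to $\widetilde G$ a quasi-split group $G^\sharp$, whose dual should control the genuine representations of $\widetilde G$. A trace formula approach to this prediction needs a theory of endoscopy. Gan, Gao and Weissman ask whether endoscopy for $\mathrm{Mp}_{2n}$ is an anomaly, or part of a theory for all Brylinski–Deligne covers [GGW, §7.3]. We construct the geometric side of that theory over $p$-adic fields.

### Previous results

* For linear groups, transfer and the fundamental lemma are due to Langlands–Shelstad, Waldspurger and Ngô [LS87, LS90, Wa97, Wa06, Ng].
* For the double cover $\mathrm{Mp}_{2n}$ they are due to W.-W. Li [Li11], after work of Adams and Renard over $\mathbb R$.
* Flicker and Kazhdan treated the lifting from Kazhdan–Patterson covers of $\mathrm{GL}_r$ to $\mathrm{GL}_r$ [FK]. Hiraga and Ikeda proved transfer for even-degree covers of $\mathrm{SL}_2$ (see [Li20]).
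* Li defined stable conjugacy for all Brylinski–Deligne covers of $\mathrm{Sp}_{2n}$ [Li20]. Adams and Herb lifted characters to real simply laced double covers [AH].
* For general covers, Shi and Zhao [SZ] computed Weissman's obstruction on each $\widetilde G_\beta$. For tori they proved that its vanishing is equivalent to nonemptiness of the L-packet. Le and Zhao [LZ] construct depth-zero supercuspidal L-packets of tame covers, also using Lie algebra endoscopy. I have not been able to compare their definitions with mine.

I know of no previous transfer theorem for general covers.

### Results

Let $\mathcal L$ be the conjugation-equivariant line bundle on $G(F)$ associated with $\widetilde G$. Its sections are the anti-genuine functions.

An *endoscopic datum* for $\widetilde G$ is an ordinary endoscopic datum $(H,s)$ of $G^\sharp$ in which $s$ is Galois-fixed and of finite order (§3.2). The element $s$ is not taken modulo the centre.

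**Theorem A (transfer factors).** *An endoscopic datum determines the following, with no auxiliary choices.*

1. *A twist $\mathbf H$ of $H$ by a torsor under its centre, and a finite map from the semisimple geometric classes of $\mathbf H$ to those of $G$.*
2. *A hermitian line bundle $\mathcal L_H$ on $\mathbf H(F)$, pulled back from the cocentre $[\mathbf H/H_{\rm sc}]$.*
3. *Isometries $\Delta(\delta,\gamma):\mathcal L_\gamma\to\mathcal L_{H,\delta}$ whenever $\delta\in\mathbf H(F)$ matches a strongly regular $\gamma\in G(F)$. They are invariant under conjugation of $\gamma$ and stable conjugation of $\delta$.*

*For data defined over a number field, these factors satisfy the product formula.*

The centralizers of matching elements are isogenous. We give them Haar measures that correspond on Lie algebras, and put

$$\Phi_f(\delta)=|D^G|^{1/2}\int_{\gamma\leftrightarrow\delta}\Delta(\delta,\gamma)f(\gamma)\,d\gamma,\qquad SO(\delta,f^H)=|D^H|^{1/2}\int_{\delta'\sim\delta}f^H(\delta')\,d\delta'.$$

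Here $D$ is the Weyl discriminant, and each integral runs over the $F$-points of one geometric class.

**Theorem B (transfer).** *For every $f\in C_c^\infty(G(F),\mathcal L)$ there is $f^H\in C_c^\infty(\mathbf H(F),\mathcal L_H)$ with $SO(\delta,f^H)=\Phi_f(\delta)$ for all strongly $G$-regular $\delta$.*

**Theorem C (fundamental lemma).** *Suppose that $G$ is reductive over $\mathcal O$, that $\mu$ is defined over $\mathcal O$, that $H$ is unramified, and that $\mu$ and $s$ have order prime to $p$. Suppose $p$ is large in terms of $\dim G$ and the ramification of $F/\mathbb Q_p$.*

*Then $\mathcal L$ and $\mathcal L_H$ have canonical sections $1_G$ and $1_{\mathbf H}$ supported on $G(\mathcal O)$ and $\mathbf H(\mathcal O)$. If $G(\mathcal O)$ and $H(\mathcal O)$ have volume one, $1_{\mathbf H}$ is a transfer of $1_G$.*

For the *principal* datum $s=0$ we have $\mathbf H=G^\sharp$. Put $K=\ker(Z_{G^\sharp}(F)\to Z_G(F))$.

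**Theorem D.**

1. *The transfers of $f$ to all endoscopic data determine all its strongly regular orbital integrals.*
2. *If $G$ is split and $s=0$, then $\mathcal L_H$ is the line bundle of the explicit cover $\widetilde G^\sharp$ in §8.2. A genuine character of $\widetilde G^\sharp$, when one exists, turns Theorem B into a transfer to the linear group $G^\sharp(F)$.*
3. *For any $G$ and $s=0$, the group $K$ acts canonically on $\mathcal L_H$. Let $\Theta$ be a stable distribution given by a locally integrable section of $\mathcal L_H^\vee$, locally constant on the regular set. Suppose it transforms under $K$ by a character $\Omega$ and is nonzero somewhere on the regular elliptic set. Then $f\mapsto\Theta(f^H)$ is nonzero if and only if $\Omega=1$. Its lift to some $\widetilde G_\beta$ is always nonzero.*

Part 3 is a harmonic-analytic form, for all reductive groups, of the phenomenon proved for tori in [SZ].

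I do not treat archimedean transfer, the full spherical Hecke algebra, or the decomposition of lifts into irreducible characters. Outside case D(2), I do not identify $\mathcal L_H$ with the line bundle of a group extension. It is always trivial on a $z$-extension.

### Method

The cover defines a degree-three étale cocycle on $[G/G]$. A transfer factor is a descent of this cocycle to the space of stable classes. Purity shows that the descent extends across the discriminant, and this controls its behaviour near singular elements.

The use of regular unipotent elements goes back to [LS87, Ko99, Ng]. The reduction to standard and nonstandard Lie algebra endoscopy follows [Wa08, Li11]. That transfer factors naturally live on a cover of $H(F)$ is Kaletha's idea in the linear case [Ka].

## 2. Cocycles

Let $k$ be a field of characteristic zero with Galois group $\Gamma$. Put $A=\mathbb Q/\mathbb Z$, also viewed inside $\mathbb C^\times$. Unless stated otherwise, cohomology is étale with coefficients $A(1)=\mu_\infty$. An *$n$-cocycle* on a stack $\mathcal X$ is a morphism $\mathcal X\to B^nA(1)$.

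### 2.1 Lines

We have $H^2(F)=A$ and $H^3(F)=0$. Let $c$ be a 3-cocycle on an $F$-stack and $x$ an $F$-point. The isomorphism classes of trivializations of $x^*c$ form an $A$-torsor, which defines a hermitian line $\mathcal L_{c,x}$.

On a variety, each such trivialization extends to an étale neighbourhood of $x$, hence to a $p$-adic neighbourhood. So these lines form a line bundle $\mathcal L_c$. For a quotient stack, this bundle is equivariant. Trivializations of $c$ give locally constant sections, and classes in $H^2$ give locally constant functions.

### 2.2 Descents

Let $\pi:\mathcal X\to\mathcal C$ be smooth, surjective and of finite type, with geometrically connected fibres. Put $\mathcal K=\mathrm{cone}(A(1)\to R\pi_*A(1))$.

A *descent* of a 3-cocycle $c$ on $\mathcal X$ is a 3-cocycle $c_0$ on $\mathcal C$ together with an isomorphism $c\cong\pi^*c_0$. Equivalently, it is a trivialization of the image of $c$ in $R\Gamma(\mathcal C,\mathcal K)[3]$.

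**Lemma 1.** *Let $\mathcal C$ be regular and excellent, with the torsion orders of the coefficients invertible on it. Let $Z\subset\mathcal C$ be closed of codimension $d\ge1$.*

1. *The map $H^2(\mathcal C,\mathcal K)\to H^2(\mathcal C-Z,\mathcal K)$ is injective.*
2. *A descent over $\mathcal C-Z$ has at most one extension to $\mathcal C$, up to contractible choice. It extends if it does so over the strict henselization at each closed point.*
3. *If $d\geq2$, it always extends.*

*Proof.* Stratify $Z$ by regular substacks $i:Y\to\mathcal C$. If $Y$ has codimension $m$, cohomological purity on $\mathcal C$ and on $\mathcal X$ gives $i^!\mathcal K=\mathcal K_Y(-m)[-2m]$, where $\mathcal K_Y$ is the cone for $\mathcal X_Y\to Y$. The fibres are connected, so $\mathcal K_Y$ lies in degrees $\ge1$. Hence $\mathcal H^j_Z(\mathcal K)=0$ for $j\le2d$. This gives (1) and uniqueness in (2).

The obstruction to extension lies in $H^3_Z(\mathcal C,\mathcal K)=H^0(\mathcal C,\mathcal H^3_Z(\mathcal K))$. Its vanishing is therefore local, and automatic if $d\geq 2$. ∎

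### 2.3 Gerbes

For a torus $S$, put $\widehat S=\mathrm{Hom}(X_*S,A)$. For connected reductive $L$ over $\bar k$,

$$H^1(BL)=H^3(BL)=0,\qquad H^2(BL)=\mathrm{Hom}(\pi_1L,A).$$

Suppose $\pi$ is a gerbe banded by a torus $S$. Then $\mathcal K$ agrees with $\widehat S[-2]$ in degrees $\le3$. So a class in $H^2(\mathcal X)$ has a *fibre class* in $H^0(\mathcal C,\widehat S)$, and the descents of a 3-cocycle form an étale $\widehat S$-torsor on $\mathcal C$. If $L$ is semisimple and simply connected, every 3-cocycle on $BL$ has a unique descent.

Over $F$, classes on $BS$ in degrees two and three are, up to constants, cup products of Galois classes with the universal Chern class. Tate–Nakayama duality therefore gives two facts.

* **(TN1)** If $c\in H^2(BS)$ has fibre class $x\in\widehat S^\Gamma$, then $c(z)-c(0)=\langle z,x\rangle$ for $z\in H^1(F,S)$. This fixes the sign of the pairing. Every character of $H^1(F,S)$ arises in this way.
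* **(TN2)** A 3-cocycle on $BS$ has a descent if and only if $S(F)$ acts trivially on its line. Indeed, the obstruction lies in $H^1(F,\widehat S)=H^2(F,X^*S)$, and $S(F)$ acts by cup product with it.

### 2.4 Covers

An étale metaplectic cover is a 4-cocycle $\mu$ on $BG$, trivialized at the base point. The stack $[G/G]$ is the stack of loops in $BG$. Integration over the circle turns $\mu$ into a 3-cocycle $\omega$ on $[G/G]$, trivialized on $1\times BG$. By the construction of $\widetilde G$ in [Zh, §2.1], we have $\mathcal L_\omega=\mathcal L$.

Fix $N\geq1$ with $N\mu\cong0$.

**Lemma 2.** *Let $L\subset G$ centralize $\gamma_0\in G(k)$. The pullback of $\omega$ along $[L/L]\to[G/G]$, $v\mapsto\gamma_0v^N$, is pulled back from $BL$.*

*Proof.* Integration is additive under concatenation of loops. So $\omega(\gamma_0v^N)\cong\omega(\gamma_0)+N\omega(v)\cong\omega(\gamma_0)$ on $[L/L]$. ∎

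## 3. Endoscopic spaces

### 3.1 The torsor of descents

Let $T$ be the abstract Cartan of $G$, with cocharacter lattice $\Lambda$, roots $R$ and Weyl group $W$. Over $\bar k$, identify $T$ with a maximal torus.

We recall some notation from [SZ, §1.3]. The restriction of $\mu$ to $BT$ gives a $W\rtimes\Gamma$-equivariant quadratic form $Q:\Lambda\to A(-1)$. Its bilinear form $b$ satisfies

$$b(\alpha^\vee,\lambda)=Q(\alpha^\vee)\langle\alpha,\lambda\rangle.\tag{1}$$

Let $\Lambda^\sharp$ be the kernel of $b$, and let $n_\alpha$ be the order of $Q(\alpha^\vee)$. We view $Q(\alpha^\vee)$ as an isomorphism $Q_\alpha:\mu_{n_\alpha}\to A[n_\alpha]$.

The group $G^\sharp$ has cocharacters $\Lambda^\sharp$, roots $\alpha^\sharp=\alpha/n_\alpha$ and coroots $\alpha^{\vee\sharp}=n_\alpha\alpha^\vee$. Let $\iota:T^\sharp\to T$ be the natural isogeny and $M$ its kernel. Then $b$ identifies $M=(\Lambda/\Lambda^\sharp)(1)$ with $\mathrm{Hom}(\Lambda/\Lambda^\sharp,A)$. By (1),

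$$b(m)(\alpha^\vee)=Q_\alpha(\alpha^\sharp(m))\qquad(m\in M).\tag{2}$$

Over $\bar k$, let $\mathcal T\to T$ be the $\widehat T$-torsor of descents of $\omega$ along $T\times BT\to T$. It is pointed over $1$.

Write $\mu|_{BT}=\sum q_{ij}x_ix_j$ in Chern classes. Integration over the circle is a derivation taking $x_i$ to the Kummer class $y_i$ on $T$. Thus $\omega=\sum q_{ij}(y_ix_j+x_iy_j)$, and $\mathcal T$ has monodromy $b$. (We fix the sign of $Q$, which does not affect $G^\sharp$, so that this holds exactly.) Therefore

$$\mathcal T=(T^\sharp\times\widehat T)/M,\qquad[tm,x]=[t,x+b(m)].$$

Pointed torsors on a connected base have no automorphisms. So this identification is canonical and $W\rtimes\Gamma$-equivariant. We also write $\iota$ for the projection $\mathcal T\to T$.

Let $e\in\mathcal T$, and let $L$ be the connected centralizer of $\iota(e)$, with roots $R_L$. The cocycle $\omega$ has a unique descent on $\iota(e)\times BL_{\rm sc}$. Subtracting it from $e$ on the maximal torus of $L_{\rm sc}$ gives a character $\kappa_e:\mathbb ZR_L^\vee\to A$.

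**Lemma 3.** *If $e=[t,x]$ and $\alpha\in R_L$, then $\kappa_e(\alpha^\vee)=x(\alpha^\vee)+Q_\alpha(\alpha^\sharp(t))$.*

*Proof.* Push $\mathcal T$ forward by evaluation at $\alpha^\vee$. This gives the $A$-torsor of descents of $\omega$ on $T\times B\mathbb G_m$. It has two trivializations over $\ker\alpha$.

The first is the unique descent on $B\mathrm{SL}_2$. For the second, (1) shows that the torsor is pulled back along $\alpha$ from the pointed torsor on $\mathbb G_m$ with monodromy $Q(\alpha^\vee)$. The two sides of the asserted formula are the coordinates of $e$ in these two trivializations.

They agree over $1$, so they agree everywhere if $\ker\alpha$ is connected. Otherwise $\alpha\in2X^*(T)$, and the subgroup generated by $T$ and the root groups of $\pm\alpha$ is $\mathrm{SL}_2\times T'$ for a torus $T'$. By Künneth, $\mu$ restricts there to a multiple of $c_2$ plus a class on $BT'$. It therefore extends to $\mathrm{GL}_2\times T'$. Both trivializations are restrictions of those for this larger group, in which $\ker\alpha$ is connected. ∎

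### 3.2 Endoscopic data

For $s\in\mathrm{Hom}(\Lambda^\sharp,A)$, put $R_s=\{\alpha\in R:s(\alpha^{\vee\sharp})=0\}$. An *endoscopic datum* is such an $s$ together with a continuous homomorphic section $\rho:\Gamma\to W\rtimes\Gamma$ that fixes $s$ and preserves a positive system of $R_s$.

Let $H$ be the quasi-split group with torus $T^\sharp$, roots $\alpha^\sharp$ for $\alpha\in R_s$, and Galois action $\rho$. Put

$$T_s=\{[t,x]\in\mathcal T:x|_{\Lambda^\sharp}=s\}.$$

This is a connected component of $\mathcal T$ and a $T^\sharp$-torsor. For $\alpha\in R_s$, define a function on $T_s$ by

$$\alpha^\sharp[t,x]=\alpha^\sharp(t)\,Q_\alpha^{-1}(x(\alpha^\vee)).$$

It is well defined by (2). Equation (1) gives $b(\alpha^{\vee\sharp}(\zeta))=Q_\alpha(\zeta)\alpha$ for $\zeta\in\mu_{n_\alpha}$. Hence the reflection in $\alpha$ acts on $T_s$ by

$$e\longmapsto e\cdot\alpha^{\vee\sharp}(\alpha^\sharp(e))^{-1}.$$

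Choose a point where $\alpha^\sharp=1$ for the simple roots of $R_s$. It is fixed by $W_H$, so $\alpha^\sharp=1$ there for every $\alpha\in R_s$. Thus

$$Z_s=\{e\in T_s:\alpha^\sharp(e)=1\text{ for all }\alpha\in R_s\}$$

is a $Z_H$-torsor, defined over $k$ by $\rho$. The *endoscopic space* is $\mathbf H=H\times^{Z_H}Z_s$. The group $H$ acts on it by conjugation, with quotient $T_s/W_H$. The map $T_s/W_H\to T/W$ defines matching.

For $e\in T_s$, the connected centralizer $H_e$ has roots indexed by $R_e=\{\alpha\in R_s:\alpha^\sharp(e)=1\}$. Lemma 3 gives the key identity

$$R_e=\{\alpha\in R_L:\kappa_e(\alpha^\vee)=0\}.\tag{3}$$

So, up to rescaling roots, $H_e$ is an ordinary endoscopic group of $L$.

**Example.** For $\mathrm{Mp}_{2n}$ and $s=(0^{n'},(\tfrac12)^{n''})$, we get $H=\mathrm{SO}_{2n'+1}\times\mathrm{SO}_{2n''+1}$. The point $Z_s$ maps to $(1^{n'},(-1)^{n''})\in T$. This recovers the correspondence of classes in [Li11], including its sign twist.

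### 3.3 Stacks of stable classes

Write $\mathbf H=(H_{\rm sc}\times Z_s)/Z_{H_{\rm sc}}$ and put

$$\mathfrak C_{\mathbf H}=[((H_{\rm sc}/\!/H_{\rm sc})\times Z_s)/Z_{H_{\rm sc}}].$$

Define $\mathfrak C_G$ in the same way. These are smooth separated Deligne–Mumford stacks. They agree with $T_s/W_H$ and $T/W$ over the strongly regular loci, and everywhere if the derived group is simply connected.

We use four properties.

* Two maps from a normal stack to one of these stacks that agree on a dense open subset of the strongly regular locus are uniquely isomorphic, because the diagonal is finite. This supplies the commutativity of all diagrams below.
* The fundamental characters make $\mathfrak C_{\mathbf H}$ a vector bundle over $[\mathbf H/H_{\rm sc}]$.
* Let $G^{\rm reg}$ be the set of regular, not necessarily semisimple, elements. Then $[G^{\rm reg}/G]\to\mathfrak C_G$ is a smooth gerbe [St].
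* Let $\epsilon\in\mathbf H(k)$ be semisimple, with connected centralizer $H_\epsilon$. Translation by $\epsilon$ gives a pro-étale chart from the henselization of $H_\epsilon/\!/H_\epsilon$ at $1$ to $\mathfrak C_{\mathbf H}$. Above it, $[\mathbf H/H]$ becomes $[H_\epsilon/H_\epsilon]$. This is Luna's slice theorem [Lu] for $H_{\rm sc}\times Z_s$, where semisimple stabilizers are connected. The same holds for $G$.

The matching map lifts to $\mathfrak C_{\mathbf H}\to\mathfrak C_G$. This is clear if $G_{\rm der}$ is simply connected. In general, take a $z$-extension $G'\to G$ with kernel $C$ and pull back $\mu$ and $s$. Then $\mathbf H'\to\mathbf H$ is a $C$-torsor, and we divide $\mathfrak C_{\mathbf H'}\to\mathfrak C_{G'}$ by $C$.

Now put

$$\pi:\mathcal X=\mathfrak C_{\mathbf H}\times_{\mathfrak C_G}[G^{\rm reg}/G]\longrightarrow\mathfrak C_{\mathbf H}.$$

Let $U\subset\mathfrak C_{\mathbf H}$ be the strongly $G$-regular locus. Over $U$, the map $\pi$ is a gerbe banded by a torus. A point $e\in T_s$ above $U$ is, by definition, a descent of $\omega$ on the corresponding fibre. By equivariance, these descents define a *tautological descent* of $\omega$ over $U$.

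**Proposition 4.** *The tautological descent extends uniquely to a descent $\Delta:\omega\cong\pi^*\omega_H$ over all of $\mathfrak C_{\mathbf H}$.*

We prove this in §5.

*Deduction of Theorem A.* Put $\mathcal L_H=\mathcal L_{\omega_H}$ and evaluate $\Delta$ on $\mathcal X(F)$. By homotopy invariance, $\omega_H$ comes from $[\mathbf H/H_{\rm sc}]$.

If $k$ is a number field, then $H^3(k)=0$ and $H^3(k_v)=0$ for all places $v$. At a rational point, a global trivialization gives a vector in the restricted tensor product of the local lines. By Brauer reciprocity, this vector is independent of the trivialization. Since $\Delta$ is defined over $k$, the map $\bigotimes_v\Delta_v$ preserves these vectors. This is the product formula. ∎

## 4. Lie algebras

Let $L$ be connected reductive and put $\mathfrak c_L=\mathfrak l/\!/L$. Let $E$ be the group of an ordinary endoscopic datum $(\kappa,\rho)$ of $L$, that is, a datum for the trivial cover.

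Over $F$, let $\Delta^{\rm Lie}$ be the Langlands–Shelstad factor for Lie algebras, without its discriminant term. We use the convention in which it transforms by $\langle\mathrm{inv},\kappa\rangle$; the opposite convention replaces $\kappa$ by $-\kappa$.

We use the following known theorems, all for normalized orbital integrals.

**(L1)** [Wa97, Wa06, Ng] For $f\in C_c^\infty(\mathfrak l(F))$, the function
$$Y\mapsto|D^L(Y)|^{1/2}\int_{X\leftrightarrow Y}\Delta^{\rm Lie}(Y,X)f(X)\,dX$$
is the stable orbital integral of a function in $C_c^\infty(\mathfrak e(F))$.

**(L2)** [Wa08, §1.8; Ng] Let $E_1,E_2$ be quasi-split. Suppose their rational cocharacter spaces are identified Galois-equivariantly, so that roots and coroots correspond up to positive multiples. Then $\mathfrak c_{E_1}=\mathfrak c_{E_2}$, and the two Lie algebras have the same space of stable orbital integrals.

**(L3)** [Ng, Théorèmes 1 and 2; Wa06] Suppose the data are unramified, $p$ is large, and hyperspecial subgroups have volume one. The characteristic functions of the integral Lie algebras match in (L1) when $\Delta^{\rm Lie}=1$ on an integral Kostant section. They match in (L2) when the cocharacter lattices agree over $\mathbb Z_{(p)}$.

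Put $\mathcal Y=\mathfrak c_E\times_{\mathfrak c_L}[\mathfrak l^{\rm reg}/L]$. Over the regular part of the Cartan subalgebra of $\mathfrak l_{\bar k}$, it becomes the classifying stack of the maximal torus. A class in $H^2(\mathcal Y)$ has *type $\kappa$* if its fibre class there is the constant $\kappa$.

**Lemma 5.**

1. *If $L$ is quasi-split, there is a class of type $\kappa$ that vanishes on the Kostant section.*
2. *Let $k=F$, and let $L$ be any simply connected semisimple group. If some regular semisimple pair $(Y_0,X_0)$ matches, then $\Delta^{\rm Lie}$ is a constant multiple of the function defined by a class of type $\kappa$.*

*Proof.* (1) The Kostant section identifies $\mathcal Y$ with $BJ_L$ over $\mathfrak c_E$, where $J$ denotes the regular centralizer. By [Ng, Proposition 2.5.1], the generic identification of centralizers extends to a homomorphism $J_L\to J_E$ over $\mathfrak c_E$. Pull back the pointed class $\kappa\in\mathrm{Hom}(\pi_1E,A)^\Gamma\subset H^2(BE)$ along $BJ_L\to BJ_E\to BE$.

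(2) Let $L^*$ be the quasi-split inner form and $Z$ its centre. Put $L_2=(L\times L)/Z$ and $L_2^*=(L^*\times L^*)/Z$, with $Z$ embedded diagonally. The group $L_2^*$ contains $L^*_{\rm ad}$ diagonally, so $L_2$ is a pure inner form of $L_2^*$. Their adjoint quotient stacks are therefore isomorphic.

The cocharacters of $L_2^*$ are the pairs $(\lambda,\lambda')$ of coweights whose difference lies in the coroot lattice. The formula $\kappa_2(\lambda,\lambda')=\kappa(\lambda-\lambda')$ defines an endoscopic datum of $L_2^*$. Pull back its class from (1) to $\mathcal Y\times\{(Y_0,X_0)\}$. The result has type $\kappa$.

By (TN1), its value at $(Y,X)$ is the pairing of $\kappa_2$ with the position of $(X,X_0)$ relative to the Kostant section. This position lies in $H^1(F,(S\times S_0)/Z)$, where $S,S_0$ are the centralizers. The pairing is the relative factor $\Delta_{III_1}(Y,X;Y_0,X_0)$ of [LS87, §3.4], computed with the admissible embeddings that send $Y,Y_0$ into the Kostant section. For these embeddings, $\Delta_I\Delta_{II}=1$ by [Ko99, Theorem 5.1]. ∎

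We also need algebraic substitutes for the logarithm. Averaging over the finite image of $W\rtimes\Gamma$ in $\mathrm{Aut}\,\Lambda$ gives an equivariant morphism $\ell:T\to\mathfrak t$ with $\ell(1)=0$ and $d\ell_1=\mathrm{id}$. On $T^\sharp$ we use $\ell\circ\iota$, identifying Lie algebras by $d\iota$.

**Lemma 6.** *Let $L$ be the connected centralizer of a rational semisimple element of $G$ or $\mathbf H$. Then $\ell$ extends uniquely to an equivariant map $L\to\mathfrak l$ defined near $1$. It identifies the henselizations of $L/\!/L$ at $1$ and of $\mathfrak c_L$ at $0$. It also identifies the stacks $[L/L]$ and $[\mathfrak l/L]$ above them.*

*Proof.* Uniqueness holds because semisimple elements are dense, so we may work over $\bar k$. Choose local coordinates $f_i$ on $L/\!/L$ at $1$ and a nondegenerate invariant form on $\mathfrak l$. Then $\ell$ becomes a Weyl-invariant 1-form on the torus. By Solomon's theorem [So], it equals $\sum a_i\,df_i$ near $1$, with invariant $a_i$. The same formula defines the extension.

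Its derivative at $1$ is equivariant and is the identity on $\mathfrak t$, so it is the identity. Luna's fundamental lemma [Lu] gives the remaining claims. ∎

## 5. The structure near a singular class

Assume either that $k=\bar k$, or that $k=F$ and $G_{\rm der}$ is simply connected. Let $\epsilon\in\mathbf H(k)$ and $\gamma_0\in G(k)$ be matching semisimple elements, and let $L$ be the connected centralizer of $\gamma_0$. Over $\bar k$, conjugate them to $e\in T_s$ and $\iota(e)$.

The Galois actions on the based root data of $H_\epsilon$ and $L$ are given by sections $\rho_\epsilon,\rho_L:\Gamma\to W\rtimes\Gamma$. They fix $e$ and $\iota(e)$ respectively. When $G_{\rm der}$ is simply connected, the stabilizer of $\iota(e)$ in $W$ is $W_L$, so the two sections differ by elements of $W_L$.

Thus $(\kappa_e,\rho_\epsilon)$ is an endoscopic datum of $L_{\rm sc}$. Let $E$ be the product of its group with $Z_L^0$. By (3), the pair $(E,H_\epsilon)$ satisfies the root hypothesis of (L2). In particular $\mathfrak c_E=\mathfrak c_{H_\epsilon}$.

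Let $V$ and $V_L$ be the henselizations of $\mathfrak c_E$ and $\mathfrak c_L$ at $0$. The charts of §3.3 and Lemma 6 give maps $Y\mapsto\delta(Y)=\epsilon\,\ell^{-1}(Y)$ and $X\mapsto\gamma(X)=\gamma_0\,\ell^{-1}(X)$. They induce an isomorphism

$$\mathcal X\times_{\mathfrak C_{\mathbf H}}V\cong V\times_{\mathfrak c_L}[\mathfrak l^{\rm reg}/L].\tag{4}$$

By Luna's lemma again, the $N$th power map is an automorphism of the stack $[L/L]$ above $V_L$. Lemma 2 then shows that $\omega$ on $V_L\times_{\mathfrak c_L}[\mathfrak l/L]$ is pulled back from $BL$.

Put $L'=L$ if $k=\bar k$, and $L'=L_{\rm sc}$ if $k=F$. In both cases $H^3(BL')=0$. So we may choose a trivialization $\tau$ of $\omega$ on $V_L\times_{\mathfrak c_L}[\mathfrak l/L']$. We claim:

> **(∗)** The tautological descent differs from the descent defined by $\tau$ by a constant character $\tilde\kappa$ of the cocharacter lattice of $L'$. Its restriction to the coroot lattice is $\kappa_e$.

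To see this, let $t$ range over the henselization of $T^\sharp_{\bar k}$ at $1$. Both $et$ and $\tau$ give descents of $\omega$ at $\gamma_0\iota(t)$ along the classifying stack of the maximal torus of $L'$. Their difference is locally constant on a connected scheme. At $t=1$, the descent $\tau$ comes from $BL'$, so the difference restricts to $\kappa_e$ by definition.

*Proof of Proposition 4.* By Lemma 1, it suffices to extend the tautological descent over each $V$ with $k=\bar k$. By (3), $\tilde\kappa$ is an endoscopic datum of $L$ with roots $R_e$. Lemma 5(1) gives a class of type $\tilde\kappa$ on the stack (4). Modify $\tau$ by this class. By (∗), the resulting descent is tautological over $U$. ∎

Now let $k=F$. Since $H^3(V)=H^3(F)=0$, we can fix a trivialization $\tau_H$ of $\omega_H$ on $V$.

**Proposition 7 (descent of transfer factors).** *There is a constant $a\in\mathbb C^\times$ such that*

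$$\Delta(\delta(Y),\gamma(X))\,\tau(X)=a\,\Delta^{\rm Lie}(Y,X)\,\tau_H(Y)$$

*for all $Y\in\mathfrak c_E(F)$ near $0$ with $\delta(Y)\in U$, and all $X\in\mathfrak l(F)$ matching $Y$.*

*Proof.* We may assume that some pair matches. In the trivializations $\tau$ and $\tau_H$, the isomorphism $\Delta$ is a class in $H^2(V\times_{\mathfrak c_L}[\mathfrak l^{\rm reg}/L_{\rm sc}])$. By (∗), it has type $\kappa_e$. So does the class representing $\Delta^{\rm Lie}$, given by Lemma 5(2) and pulled back from $\mathfrak l_{\rm sc}$.

The image of their difference in $H^2(V,\mathcal K)$ vanishes on a dense open subset. It therefore vanishes, by Lemma 1. So the difference comes from $H^2(V)=H^2(F)$ and is constant. This identity spreads to an étale neighbourhood of $0$, where we evaluate it on $F$-points. ∎

## 6. Proof of Theorem B

**Step 1: reduction to simply connected $G_{\rm der}$.** Take a $z$-extension $G'\to G$ with kernel $C$. By uniqueness in Proposition 4, the pair $(\omega_{H'},\Delta')$ is the pullback of $(\omega_H,\Delta)$.

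Since $H^1(F,C)=0$, the maps $G'\to G$ and $\mathbf H'\to\mathbf H$ are surjective on $F$-points. They map each class above a strongly regular class isomorphically onto it. Write $f$ as the integral of some $f'$ along $C(F)$. The integral along $C(F)$ of a transfer of $f'$ is then a transfer of $f$.

**Step 2: local transfer.** Let $\epsilon\in\mathbf H(F)$ be semisimple, with $H_\epsilon$ quasi-split. Let $\gamma_1,\dots,\gamma_r$ represent the semisimple $G(F)$-classes matching it, with centralizers $L_i$.

Every element of $G(F)$ with the same image as $\epsilon$ in $T/W$ lies in a slice neighbourhood of some $\gamma_i$. By a partition of unity, $f$ is a sum of sections supported in these neighbourhoods and a section whose contribution to $\Phi_f$ vanishes near $\epsilon$.

Apply Harish-Chandra descent to each piece. That is, lift it to a compactly supported section on $G(F)\times(\text{slice})$ and integrate over $G(F)$. This works for any equivariant line bundle. On the slice, $\tau$ trivializes $\mathcal L$. By Proposition 7, we obtain $f_i\in C_c^\infty(\mathfrak l_i(F))$ with

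$$\Phi_f(\delta(Y))=\sum_i|D^{L_i}(Y)|^{1/2}\int_{X\leftrightarrow Y}\Delta_i^{\rm Lie}(Y,X)f_i(X)\,dX\cdot\tau_H(Y)$$

for $Y$ near $0$. The ratios of discriminants are constant near $0$ and have been absorbed into the $f_i$.

By (L1), the $i$th summand is a stable orbital integral on $\mathfrak e_i(F)$. By (L2), it is one on $\mathfrak h_\epsilon(F)$. So near $0$, the function $\Phi_f(\delta(Y))/\tau_H(Y)$ is a stable orbital integral on $\mathfrak h_\epsilon(F)$.

**Step 3: gluing** (compare [LS90, §2.2]). We may assume $\mathbf H(F)\neq\emptyset$. Then $\mathbf H\cong H\theta$ for an inner automorphism $\theta\in H_{\rm ad}(F)$. Since $H$ is quasi-split, we may take $\theta$ in the torus $T_0$ of a Borel pair of $H_{\rm ad}$.

Choose a $z$-extension $H_1\to H$ with kernel $C$, and put $\mathbf H_1=H_1\theta$. This is a coset in the connected quasi-split group $H_1\rtimes T_0$, whose derived group is simply connected. Hence $\mathfrak C_1=\mathbf H_1/\!/H_1$ is smooth. By [Ko82, Theorem 4.1 and Lemma 3.3], every point of $\mathfrak C_1(F)$ is the class of a rational semisimple element with connected quasi-split centralizer.

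Pull $\Phi_f$ back to $\mathfrak C_1(F)$. By Step 2 and Harish-Chandra descent on $\mathbf H_1$, it is a stable orbital integral near each point. Stable orbital integrals are preserved by multiplication by locally constant functions on $\mathfrak C_1(F)$. So $\psi\Phi_f$ is a stable orbital integral for every $\psi\in C_c^\infty(\mathfrak C_1(F))$.

The map $T_s/W_H\to T/W$ is finite, so the support of $\Phi_f$ is relatively compact modulo $C(F)$. Choose $\psi$ whose integral along $C(F)$ is $1$ on this support. Take a section with stable orbital integrals $\psi\Phi_f$ and integrate it along $C(F)$. The result is $f^H$. ∎

## 7. Proof of Theorem C

Replace $A$ by its prime-to-$p$ part, and take $N$ prime to $p$.

**The units.** All the spaces of §3 have natural smooth models over $\mathcal O$. The tautological descent extends over the model of $U$, because it is a section of an ind-finite étale cover. The complement of the union of this model with the generic fibre has codimension at least two in $\mathfrak C_{\mathbf H}$. So $(\omega_H,\Delta)$ extends over $\mathcal O$, by Lemma 1(3).

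Since $H^2(\mathcal O)=H^3(\mathcal O)=0$, the line at any integral point $x$ has a canonical vector $1_x$. These vectors define $1_G$ and $1_{\mathbf H}$. Moreover,

$$\Delta(\delta,\gamma)1_\gamma=1_\delta\qquad\text{for }(\delta,\gamma)\in\mathcal X(\mathcal O).\tag{5}$$

An unramified $z$-extension reduces us to simply connected $G_{\rm der}$, as in §6.

**Descent on $G$.** If the class of $\delta$ in $T_s/W_H$ is not integral, both orbital integrals vanish. Otherwise $\delta$ has a topological Jordan decomposition $\delta=\epsilon\exp Y$, with $\epsilon\in\mathbf H(F)$ of order prime to $p$. To form it, regard $\mathbf H$ as a component of the group $H\times^{Z_H}\langle Z_s\rangle$, where $\langle Z_s\rangle$ is the subgroup of $\mathcal T$ generated by $Z_s$. Its component group has order prime to $p$.

By Lang's theorem and Hensel's lemma, $\epsilon$ matches some $\gamma_0\in G(\mathcal O)$ of order prime to $p$. Its centralizer $L$ is reductive over $\mathcal O$, and $\gamma_0$ is unique up to $G(\mathcal O)$-conjugacy [Ko86, Proposition 7.1]. So the elements of $G(\mathcal O)$ matching $\delta$ form the set

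$$G(\mathcal O)\times^{L(\mathcal O)}\{\gamma_0\exp X:X\in\mathfrak l(\mathcal O),\ X\leftrightarrow Y\}.$$

Define $e,\kappa_e,\rho_\epsilon,E$ as in §5.

Lemma 2 holds over $\mathcal O$. So the pullback of $\omega$ to $[L/L_{\rm sc}]$ along $v\mapsto\gamma_0v^N$ has an integral trivialization. At $v=\exp(X/N)$ with $X$ integral, its value is $1_{\gamma_0\exp X}$. It differs from the tautological descent by $\kappa_e$: repeat the proof of (∗) with the connected family $et^N$, $t\in T^\sharp$.

Let $X_0$ be the point of an integral Kostant section matching $Y$, and put $\gamma_*=\gamma_0\exp X_0$. By (TN1),

$$\Phi_{1_G}(\delta)=I(Y)\cdot\Delta(\delta,\gamma_*)1_{\gamma_*},\tag{6}$$

where

$$I(Y)=|D^L(Y)|^{1/2}\int_{X\in\mathfrak l(\mathcal O),\ X\leftrightarrow Y}\langle\mathrm{inv}(X_0,X),\kappa_e\rangle\,dX.$$

Here $L(\mathcal O)$ has volume one. This agrees with the normalization for $L_{\rm sc}\times Z_L^0$, since isogenous groups over a finite field have the same number of points.

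**Case 1: $\rho_\epsilon$ is ramified.** An integral element of order prime to $p$ has unramified connected centralizer. So no stable conjugate of $\delta$ is integral, and $SO(\delta,1_{\mathbf H})=0$. We show that $I(Y)=0$, following [Ko86, Proposition 7.5].

Extend $\kappa_e$ to a character $\kappa'$ of the coweight lattice of $L$. Then $a_\sigma=\rho_\epsilon(\sigma)\kappa'-\kappa'$ is a cocycle with values in the Cartier dual of $Z_{L_{\rm sc}}$. Conjugation by $g\in L_{\rm ad}(\mathcal O)$ multiplies the integrand by the pairing of $a$ with the image of $g$ in $H^1(F,Z_{L_{\rm sc}})$. These images are exactly the unramified classes.

If $I(Y)\ne0$, then $a$ is unramified by local duality. So for $\sigma$ in inertia, $\rho_\epsilon(\sigma)$ acts as an element of $W_L$ fixing $\kappa'$. Now $\kappa'$ lies in the torus of a simply connected group, so its stabilizer is the Weyl group of $R_e$, by Steinberg's theorem. Since $\rho_\epsilon(\sigma)$ preserves a positive system of $R_e$, it acts trivially. This contradicts ramification.

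**Case 2: $\rho_\epsilon$ is unramified.** By Lang's theorem, $H$ has a maximal torus over $\mathcal O$ with Galois action $\rho_\epsilon$. The element $e$ is an integral point of the corresponding coset in $\mathbf H$. Use this point for $\epsilon$, and take $Y$ in an integral Kostant section of its centralizer. This replaces $\delta$ by a stable conjugate in $\mathbf H(\mathcal O)$.

The element $\gamma_*$ has regular reduction, so $(\delta,\gamma_*)\in\mathcal X(\mathcal O)$. By (5), (6) and both parts of (L3),

$$\Phi_{1_G}(\delta)=SO^{E}(Y,1_{\mathfrak e(\mathcal O)})\,1_\delta=SO^{H_\epsilon}(Y,1_{\mathfrak h_\epsilon(\mathcal O)})\,1_\delta.$$

It remains to identify this with $SO(\delta,1_{\mathbf H})$. An integral stable conjugate $\delta'$ of $\delta$ defines an $F$-point of $H/H_\epsilon$. This point is integral, because $H/H_\epsilon\to\mathbf H$ is finite over $\mathcal O$. It lifts to $H(\mathcal O)$ by Lang's theorem. So the elements $\delta'$ form the set

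$$H(\mathcal O)\times^{H_\epsilon(\mathcal O)}\{\epsilon\exp Y':Y'\in\mathfrak h_\epsilon(\mathcal O),\ Y'\sim Y\}.$$

They all define the same integral point of the separated stack $\mathfrak C_{\mathbf H}$, so $1_{\delta'}=1_\delta$. This gives the required identity. ∎

## 8. Proof of Theorem D

### 8.1 Inversion

Let $\gamma\in G(F)$ be strongly regular, with centralizer $S$. If $S(F)$ acts nontrivially on $\mathcal L_\gamma$, the orbit supports no invariant functional, and its orbital integrals are zero.

Otherwise, by (TN2), the fibre $\mathcal T_\gamma$ has an $F$-point. Its $F$-points form a torsor under $\widehat S^\Gamma$. Each such point $e$ lies in some $T_s$, with $s$ fixed by the Galois action of $S$. Modifying that action by the Weyl group of $R_s$, so that it preserves a positive system, gives an endoscopic datum. The torus $S^\sharp$ embeds in the quasi-split group $H$ [Ko82, Corollary 2.2]. So $e$ defines an element $\delta_e\in\mathbf H(F)$ matching $\gamma$.

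By construction,

$$\Delta(\delta_e,\gamma)^{-1}\Phi_f(\delta_e)=\sum_{\gamma'}\theta_e(\gamma')\,O(\gamma',f).$$

The sum runs over the rational classes in the stable class of $\gamma$. The term $O(\gamma',f)$ is the normalized orbital integral, and $\theta_e(\gamma'):\mathcal L_{\gamma'}\to\mathcal L_\gamma$ is the identification given by the descent $e$.

By (TN1), $\theta_{e+x}(\gamma')=\langle\mathrm{inv}(\gamma,\gamma'),x\rangle\theta_e(\gamma')$. Let $x$ run over representatives of the characters of $H^1(F,S)$. Fourier inversion gives

$$O(\gamma,f)=\frac1{|H^1(F,S)|}\sum_x\Delta(\delta_{e+x},\gamma)^{-1}\Phi_f(\delta_{e+x}).$$

This proves D(1).

### 8.2 Split groups

Let $G$ be split and pinned, and let $s=0$. Let $\widetilde T^\sharp$ be the commutative cover of $T^\sharp(F)$ pulled back from $\widetilde G$.

The cocycle $\mu$ is canonically trivial on unipotent subgroups, so unipotent elements have canonical lifts. For a simple root $\alpha$, put

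$$\tilde w_\alpha(a)=\tilde x_\alpha(a)\tilde x_{-\alpha}(-a^{-1})\tilde x_\alpha(a),\qquad\tilde h_\alpha(a)=\tilde w_\alpha(a)\tilde w_\alpha(-1).$$

Let $u=\prod x_\beta(1)$, the product over all simple roots, and let $u_\alpha$ be this product with $\alpha$ omitted.

The element $\iota(t)u$ is regular for every $t\in T^\sharp(F)$. When $\iota(t)$ is regular, $\tilde t\tilde u$ is conjugate to $\tilde t$. So $\Delta(t,\iota(t))$ extends to an isomorphism between the line bundle of $\widetilde T^\sharp$ and $\mathcal L_H|_{T^\sharp(F)}$.

The latter bundle is $T^\sharp_{\rm sc}(F)$-equivariant, since it comes from the cocentre. We claim that $\alpha^{\vee\sharp}(x)$ acts as multiplication by $\tilde h_\alpha(x^{n_\alpha})$.

Fix a strongly $G$-regular $t$. Put $a=x^{n_\alpha}$ and $y=x+\alpha^\sharp(t)^{-1}x^{-1}$. Then $a+\alpha(\iota t)^{-1}a^{-1}=P(y)$ for a polynomial $P$. The Steinberg relations give

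$$\tilde x_{-\alpha}(a^{-1})\tilde h_\alpha(a)=\tilde x_\alpha(a)\tilde w_\alpha(-1)\tilde x_\alpha(a^{-1}).$$

It follows that, for all but finitely many $x$, the element $\tilde h_\alpha(a)\tilde t$ is conjugate to

$$\tilde g(y)=\tilde x_\alpha(P(y))\,\tilde w_\alpha(-1)\,\tilde t\,\tilde u_\alpha.$$

Every $g(y)$ lies in a Coxeter double coset of the opposite Borel subgroup, so it is regular [St, §8]. The class of $\alpha^{\vee\sharp}(x)t$ depends only on $y$. Thus we obtain a map $\mathbb A^1\to\mathcal X$ lying above a single point of the cocentre of $G^\sharp$.

The section $\tilde g(y)$ comes from an algebraic trivialization of $\omega$ on this line. Since $H^2(\mathbb A^1)=H^2(F)$, its image under $\Delta$ is constant. Comparing with $x=1$ proves the claim.

Consequently $\mathcal L_H$ is the line bundle of

$$\widetilde G^\sharp=(G^\sharp_{\rm sc}(F)\rtimes\widetilde T^\sharp)/T^\sharp_{\rm sc}(F),$$

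where $\alpha^{\vee\sharp}(x)$ is identified with $\tilde h_\alpha(x^{n_\alpha})$. This proves D(2).

### 8.3 Weissman's obstruction

Let $G$ be arbitrary and $s=0$. By (2), an element $z\in K$ gives a pointed class $b(z)\in\mathrm{Hom}(\pi_1G,A)^\Gamma\subset H^2(BG)$.

Translation by $z$ changes the tautological descent by $b(z)$. By uniqueness, it changes its extension by the same class, which vanishes on the trivial torsor. We obtain an action of $K$ on $\mathcal L_H$ with

$$\Delta(z\delta,\gamma)=z\circ\Delta(\delta,\gamma).$$

For split $G$, §8.2 identifies this action with multiplication by $K\subset\ker(\widetilde T^\sharp\to\widetilde G)$. This is the embedding used to define Weissman's obstruction in [SZ, §4.1].

Normalize $\Theta$ by $|D^H|^{1/2}$. By the Weyl integration formula, its normalized lift is

$$\Theta^G(\gamma)=\sum_{\delta\in S^\sharp(F),\ \iota(\delta)=\gamma}\Theta(\delta)\circ\Delta(\delta,\gamma),$$

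where $S$ is the centralizer of $\gamma$. If $\Omega\neq1$, the sum over each $K$-orbit vanishes.

Suppose $\Omega=1$. Choose a strongly $G$-regular elliptic $\delta$ with $\Theta(\delta)\ne0$. Elliptic tori transfer to all inner forms [Ko86, §10], so $\delta$ matches some $\gamma\in G(F)$. The rational classes $\gamma'$ in its stable class form the group $\mathfrak D=\mathrm{im}(H^1(F,S_{\rm sc})\to H^1(F,S))$.

The other terms in the sum are indexed by $m\delta$, with $m\in\ker(S^\sharp\to S)(F)$. As $\gamma'$ varies, the ratio of $\Delta(m\delta,\gamma')$ to $\Delta(\delta,\gamma')$ transforms by the character $b(m)$ of $\mathfrak D$.

By ellipticity, $H^1(F,S_{\rm sc})=X_*(S_{\rm sc})_\Gamma$. So this character is trivial exactly when $b(m)$ kills every coroot. By (2), this means $m\in K$. Hence

$$\sum_{\gamma'}\Theta^G(\gamma')\circ\Delta(\delta,\gamma')^{-1}=|\mathfrak D|\,|K|\,\Theta(\delta)\ne0.$$

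Finally, let $\beta$ be a basic isocrystal. The pairs $([G/G],\omega)$ and $([G_\beta/G_\beta],\omega_\beta)$ become isomorphic over $\mathrm{Spec}\,\breve F/\mathrm{Frob}^{\mathbb Z}$. This base change is an equivalence on étale cochains [SZ, Lemma 1.2.5]. So the two covers give the same $\mathcal L_H$.

The two actions of $z\in K$ differ by the value of $b(z)$ at $\beta$. Up to the sign convention, this value is $b(z)(\mathrm{Kott}\,\beta)$ [SZ, proof of Theorem 4.3.9]. Since $b$ is injective on $K$, every character of $K$ arises from some basic $\beta$. Choose $\beta$ to cancel $\Omega$ and apply the preceding argument to $\widetilde G_\beta$. ∎
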